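\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[top=2.6cm,bottom=2.4cm,left=2.4cm,right=2.4cm]{geometry}
\usepackage[colorlinks]{hyperref}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\sha}{\mathord}{mcy}{"58}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{ithm}{Theorem}
\renewcommand{\theithm}{\Alph{ithm}}
\newtheorem{iconj}[ithm]{Conjecture}
\newtheorem{icor}[ithm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\rH}{\mathrm H}
\newcommand{\bT}{\mathbf T}
\newcommand{\bH}{\mathbf H}
\newcommand{\bn}{\mathbf n}
\newcommand{\bl}{{\boldsymbol\ell}}
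\newcommand{\fX}{\mathfrak X}
\newcommand{\fP}{\mathfrak P}
\newcommand{\sL}{\mathscr L}
\newcommand{\cO}{\mathcal O}
\newcommand{\Lur}{\Lambda^{\rm ur}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\fin}{fin}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\chr}{char}
\DeclareMathOperator{\Sel}{Sel}

\begin{document}

\title[The structure of anticyclotomic Selmer groups at split primes]{On the structure of the anticyclotomic Selmer groups of rational elliptic curves at split primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/\Q$ be an elliptic curve, $K$ an imaginary quadratic field satisfying the Heegner hypothesis, and $p$ any prime split in $K$. We determine, up to pseudo-isomorphism, the Selmer group in the main conjecture for the Bertolini--Darmon--Prasanna $p$-adic $L$-function, in terms of the Kolyvagin derivatives of that function. Nothing is assumed about $E[p]$ or the reduction at $p$, and $p=2$ is allowed. In the Eisenstein case where Castella--Grossi--Lee--Skinner computed its characteristic ideal, we determine the module up to isomorphism. Using the Birch--Swinnerton-Dyer formula in rank at most one announced by OpenAI, we also deduce the main conjecture at $p=2$ for every $E$.
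\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection{Statement of the main results}

Let $E/\Q$ be an elliptic curve of conductor $N$ and let $p$ be a prime. Fix an embedding $\overline\Q\hookrightarrow\overline\Q_p$. Throughout the paper, $K$ is an imaginary quadratic field of discriminant $D_K$ subject to three hypotheses:
\begin{gather}
\text{$p=v\bar v$ is split, with $v$ given by the embedding;}\tag{spl}\label{spl}\\
\text{all prime factors of $N$ are split;}\tag{Heeg}\label{Heeg}\\
\text{$2\nmid D_K$ and $D_K\neq-3$.}\tag{disc}\label{disc}
\end{gather}
Let $K_\infty/K$ be the anticyclotomic $\Z_p$-extension and $\gamma$ a topological generator of its Galois group $\Gamma$. Put $\Lambda=\Z_p[[\Gamma]]$, $Q={\rm Frac}(\Lambda)$, and $\Lur=W[[\Gamma]]$ with $W=W(\overline\F_p)$. Let $\Psi:G_K\to\Lambda^\times$ be the tautological character and $\rho$ the representation of $G_\Q$ on $T=T_pE$. Write $\Sigma$ for the set of primes of $K$ dividing $Np$, and $K^\Sigma$ for the maximal extension unramified outside $\Sigma$.

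Let $\fX_E$ be the Pontryagin dual of the group of classes in $\rH^1(K^\Sigma/K_\infty,E[p^\infty])$ that are locally trivial above $\Sigma\setminus\{v\}$. The construction of Bertolini--Darmon--Prasanna \cite{BDP,Bra,CH} gives an element $\sL_E\in\Lur$ whose square $\mathcal L_E$ interpolates central values of anticyclotomic twists of $L(E/K,s)$. Our normalizations are fixed in \S\ref{ss:complex} and \S\ref{ss:Lp}.

\begin{iconj}\label{conj}
The module $\fX_E$ is $\Lambda$-torsion, and $\chr_\Lambda(\fX_E)\Lur=(\mathcal L_E)$.
\end{iconj}

Castella, Grossi, Lee and Skinner \cite[Thm.~C]{CGLS} proved this under the two hypotheses
\begin{gather}
\text{$p\nmid2N$, and $E[p]^{ss}=\F_p(\phi)\oplus\F_p(\omega\phi^{-1})$ with $\phi|_{G_{\Q_p}}\neq1,\omega$;}\tag{Eis}\label{Eis}\\
{\rm corank}_{\Z_p}\Sel_{p^\infty}(E/K)=1,\tag{Sel}\label{Sel}
\end{gather}
where $\omega$ is the mod $p$ cyclotomic character. Hypothesis \eqref{Sel} was later removed in \cite{CGS}, and the condition on $\phi$ in \cite{KY}. These results compute a characteristic ideal. Our aim is to compute the module itself.

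For a square-free product $n$ of inert primes, Kolyvagin's derivative operator applied to the $p$-adic $L$-function of tame conductor $n$ yields an element $\sL_{E,n}\in\Lur$; see \eqref{eq:defL}. We take limits of these elements along a fixed non-principal ultrafilter $\mathscr U$ on $\mathbb N$. Let $\tau$ be complex conjugation, put
\[
L=K_\infty(E[p^\infty]),\qquad\mathcal H=\Gal(K^\Sigma/L),
\]
and write ${}^gz=gzg^{-1}$. By Lemma~\ref{lem:image} we may fix $g_0,g_1\in G_K$ with
\[
\rho(g_0)=1,\quad\Psi(g_0)=\gamma^2,\qquad\rho(g_1)=\rho(\tau),\quad\Psi(g_1)=1.
\]

A \emph{Kolyvagin sequence of type $z\in\mathcal H$} is a sequence $\bl=(\ell_k)$ of inert primes, with a place of $\overline\Q$ above each, whose Frobenius elements tend to $\tau z$ in $\Gal(K^\Sigma/\Q)$. Its \emph{weight} is $0$ if $z=1$; it is $1$ if $z\neq1$ has the form $z_0({}^{g_1}z_0)^{\pm1}$ with $z_0\in\mathcal H$; and it is $2$ otherwise. A \emph{system} is a finite set $\bn=\{\bl_1,\dots,\bl_r\}$ of Kolyvagin sequences such that $n_k=\ell_{1,k}\cdots\ell_{r,k}$ is square-free for almost all $k$, that is, for all $k$ in a member of $\mathscr U$. Its weight is the sum of the weights of its members. We shall see that
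\[
\sL_E(\bn):=\lim_k\sL_{E,n_k}
\]
exists in $\Lur$. Let $\Theta_i\subset\Lur$ be the ideal generated by the $\sL_E(\bn)$ with $\bn$ of weight at most $2i$.

\begin{ithm}\label{thm:B}
For every $E$ and every prime $p$, the module $\fX_E$ is free of finite rank over $\Z_p$, the element $\sL_E$ has $\mu$-invariant zero and generates $\Theta_0$, and there is a pseudo-isomorphism
\[
\fX_E\otimes_\Lambda\Lur\;\sim\;\bigoplus_{i\geqslant1}\bigl(\Theta_i/\Theta_{i-1}\bigr)^{\oplus2}.
\]
In particular $\chr_\Lambda(\fX_E)\Lur\supset(\mathcal L_E)$, with equality if and only if the $\sL_E(\bn)$ have no common prime factor.
\end{ithm}

The first derivatives already carry finer information. For $\bl$ of type $z$, the ratio $\sL_E(\bl)/\sL_E$ turns out to lie in $Q$, and its class $\beta(z)\in Q/\Lambda$ depends only on $z$. Put $b(z,z')=\beta(zz')-\beta(z)-\beta(z')$, and let $\mathfrak Y$ be the $\Lambda$-module spanned by the functions
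\[
\Phi_z:G_{K_\infty}\times\mathcal H\to Q/\Lambda,\qquad\Phi_z(g,z')=\gamma^2\,b({}^gz,z')-b({}^{g_0g}z,z')\qquad(z\in\mathcal H).
\]
The group $G_{K_\infty}$ acts on $\mathfrak Y$ by right translation in $g$. Define
\[
\fX_E^{\rm an}:=\bigl(\mathfrak Y\otimes_{\Z_p}\Hom(T,\Z_p)\bigr)_{G_{K_\infty}}\big/(\text{$\Z_p$-torsion}).
\]
No Selmer group enters this definition. Put $\nu=\gamma^2-\gamma^{-2}$; for odd $p$ this is a unit times $\gamma-1$.

\begin{ithm}\label{thm:C}
For every $E$ and $p$ there is an injection of $\Lambda$-modules $\fX_E^{\rm an}\hookrightarrow\nu\fX_E$ with finite cokernel. It is an isomorphism if $\rho(G_\Q)$ contains a scalar that is not congruent to $1$ modulo $p$.
\end{ithm}

\begin{icor}\label{cor:D}
Under the hypotheses \eqref{Eis} and \eqref{Sel} of \cite[Thm.~C]{CGLS}, the $\Lambda$-modules $\fX_E$ and $\fX_E^{\rm an}$ are isomorphic.
\end{icor}

Our last result concerns Conjecture~\ref{conj} and its extension to all the Fitting ideals. Cases (b) and (c) rely on the preprint \cite{OAI}, whose main result is recalled as Theorem~\ref{thm:OAI}. Nothing else in this paper depends on it.

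\begin{ithm}\label{thm:E}
Suppose that one of the following holds:
\begin{itemize}
\item[(a)] $E[p]\otimes\overline\F_p$ is reducible;
\item[(b)] $K$ satisfies \eqref{Sel};
\item[(c)] $p=2$.
\end{itemize}
Then Conjecture~\ref{conj} holds. Moreover, for all $i\geqslant0$ the equalities
\[
{\rm Fitt}_{2i}(\fX_E)\Lur=\Theta_i^2,\qquad{\rm Fitt}_{2i+1}(\fX_E)\Lur=\Theta_i\Theta_{i+1}
\]
hold after localization at any height one prime.
\end{ithm}

\begin{rem}
We do not prove Conjecture~\ref{conj} when $p$ is odd, $E[p]$ is irreducible, and \eqref{Sel} fails. In that case Theorem~\ref{thm:B} shows that the equality with $p$ inverted implies all the conclusions of Theorem~\ref{thm:E}. Also, when $\fX_E[\nu]\neq0$ our results determine $\fX_E$ only up to pseudo-isomorphism.
\end{rem}

\subsection{Method of proof and outline of the paper}

In general the Heegner points over $K_\infty$ cannot be made norm-compatible, so the $\Lambda$-adic Kolyvagin system of \cite{Ho,CGLS} is not available. We replace it by an exact formula. To each system $\bn$ of $r$ sequences, Galois cohomology attaches an alternating matrix $B_\bn$ of size $2r$ over $Q$, and we prove that
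\begin{equation}\label{eq:intro-Pf}
\sL_E(\bn)=\Pf(B_\bn)\cdot\sL_E.
\end{equation}
Unlike a divisibility, such an identity can be checked at characters of finite order. There it involves only Heegner points of fixed conductor at $p$ and linear algebra over a $p$-adic field, so neither the reduction type nor $E[p]$ plays a role.

The two sides of \eqref{eq:intro-Pf} are prepared in \S\ref{sec:alg} and \S\ref{sec:an}, and the identity is proved in \S\ref{sec:Kol}. In \S\ref{sec:BCD} we show that the polar part of $B_\bn$ comes from a non-degenerate pairing on $\fX_E$, and deduce Theorems~\ref{thm:B} and~\ref{thm:C}. The weights are introduced for the sake of the prime $(\gamma-1)$, where complex conjugation restricts what a single auxiliary prime can detect. This is also the prime that forced \eqref{Sel} in \cite{CGLS}. Theorem~\ref{thm:E} is proved in \S\ref{sec:E}; for $p=2$ we use that all quadratic twists of $E$ are congruent.

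\subsection{An example}

The curve $y^2+y=x^3+x^2-2x$ has conductor $389$ and rank two. It is supersingular at $2$, and its $2$-torsion is irreducible. Both $2$ and $389$ split in $K=\Q(\sqrt{-7})$. Thus Theorems~\ref{thm:B} and~\ref{thm:E} apply with $p=2$, although \eqref{Eis} and \eqref{Sel} both fail.

\subsection{Relation to previous works}

For odd Eisenstein primes, Conjecture~\ref{conj} was proved for good reduction in \cite{CGLS,CGS,KY}, and multiplicative and potentially good ordinary reduction are treated in \cite{KY,KY2}. Our deduction of case (a) from Theorem~\ref{thm:B} is their method, which goes back to Greenberg--Vatsal \cite{GV}. For odd non-Eisenstein primes see \cite{BCS,LN} and the references there. Refinements of a different kind, equivariant or at finite layers, appear in \cite{CS,KPR}. We know of no earlier determination of the higher Fitting ideals of $\fX_E$ at Eisenstein primes, and of no earlier proof of Conjecture~\ref{conj} at $p=2$ for general $E$.

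The idea of reading the structure of a Selmer group from derivatives is due to Kolyvagin \cite{Ko}; Kurihara \cite{Ku} developed it for cyclotomic $p$-adic $L$-functions. Proving an exact formula by comparing two Kolyvagin systems is the strategy of Mazur--Rubin \cite{MR2}, and limits of auxiliary primes along an ultrafilter are taken from Sweeting \cite{Sw}. Lemma~\ref{lem:log} is a form of the $p$-adic Waldspurger formula of \cite{BDP,CH,LZZ}; see also \cite{BT} for arbitrary reduction. For odd $p$ the vanishing of $\mu(\sL_E)$ is essentially due to Hida \cite{Hi} and Hsieh \cite{Hs}. We follow their reduction to a linear relation between Serre--Tate expansions, and exclude that relation by a short monodromy argument which also works for $p=2$. Congruences modulo $2$ between the Heegner points of quadratic twists were exploited by Kriz--Li \cite{KL}.

\section{Algebraic side}\label{sec:alg}

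In this section we present $\fX_E$ by means of a square matrix, and study the effect of allowing ramification at a system.

Fix compatible primitive $p^m$-th roots of unity $\zeta_m$, and use them to identify $\Z_p(1)$ with $\Z_p$ as a group. Fix a basis $e_1,e_2$ of $T$ in which the Weil pairing has matrix $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Put $V=T\otimes\Q_p$, let $\bT=T\otimes\Lambda$ with $G_K$ acting by $\rho\otimes\Psi$, and put $M_E=\Hom_{\rm cts}(\bT,\mu_{p^\infty})$. Let $\epsilon$ be the cyclotomic character. For $a\in\Z_p^\times$ let $\eta_a\in G_K^{\rm ab}$ be the element of the inertia group at $v$ with $\epsilon(\eta_a)=a$. Frobenius elements are arithmetic.

\subsection{Galois images}

\begin{lemma}\label{lem:image}
The elements $g_0$ and $g_1$ exist, and $\rho(G_K)=\rho(G_\Q)$. The group $\rho(G_{K_\infty})$ equals $\rho(G_\Q)$ if $p$ is odd; in all cases it contains a scalar $c\neq1$ and spans $\End(V)$. Over a field of characteristic zero, no line is stable under all the operators
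\[
[\rho(g),\rho(\tau)]=\rho(g)\rho(\tau)-\rho(\tau)\rho(g),\qquad g\in G_{K_\infty}.
\]
\end{lemma}

\begin{proof}
Since $D_K$ is prime to $Np$, inertia at a prime factor of $D_K$ contains an element $i\notin G_K$ with $\rho(i)=1$. Hence $\rho(G_K)=\rho(G_\Q)$, and we may take $g_0=gig^{-1}i^{-1}$ with $\Psi(g)=\gamma$. The field $K'=K_\infty\cap\Q(E[p^\infty])$ is fixed by $i$ and $g_0$, so it is $\Q$ for odd $p$ and at most quadratic for $p=2$. In the latter case it is unramified outside $2$, and it is fixed by $\eta_{-1}$ because $\Gamma$ is torsion-free. So $K'\subset\Q(\sqrt2)$. As $\rho(G_{K_\infty})=\rho(G_{K'})$ and $K'$ is real, $g_1$ exists, and the second assertion follows from Serre's open image theorem or the theory of complex multiplication. The displayed operators therefore span all endomorphisms interchanging the two eigenlines of $\rho(\tau)$, and these have no common stable line.
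\end{proof}

\begin{lemma}\label{lem:local}
Let $w\mid p$. Then $\rH^0(K_w,M_E)$ is finite, and $\rH^0(K_w,\bT/\fP\bT)=0$ for every prime $\fP\subset\Lambda$ of height at most one.
\end{lemma}

\begin{proof}
It suffices to show that $T\otimes\Bbbk(\Psi^{\pm1})$ has no $G_{K_w}$-invariants, where $\Bbbk$ is the residue field of a height one prime. In characteristic $p$, an open subgroup acts through a non-trivial scalar character. In characteristic zero, an invariant gives a subcharacter of $V\otimes\Bbbk$ that factors through the decomposition group in $\Gamma$. This character is de Rham, and inertia is open in $\Gamma$. So a power of it comes from an anticyclotomic algebraic Hecke character, and its crystalline Frobenius has weight $0$. But over any finite extension of $\Q_p$, Frobenius on $D_{\rm cris}(V)$ has only the weights $-1$ and $-2$.
\end{proof}

\subsection{Selmer complexes}\label{ss:complex}

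Let $R$ be a complete Noetherian local ring with finite residue field of characteristic $p$. Let $S\supset\{v,\bar v\}$ be a finite set of primes, and let $M$ be a finite free $R$-module with a continuous action of $\Gal(K^S/K)$. Set
\[
C_S(M)={\rm Cone}\bigl({\rm R}\Gamma(K^S/K,M)\to{\rm R}\Gamma(K_v,M)\bigr)[-1].
\]
This complex is perfect and commutes with base change \cite{Ne}; the case $p=2$ causes no trouble, as $K$ has no real place. Over the residue field it has $\rH^0=0$, it has $\rH^3=0$ by Poitou--Tate duality, and its Euler characteristic is zero. It is therefore represented by a square matrix $D:R^e\to R^e$ in degrees $1$ and $2$. Up to a unit, $\mathcal F_S(M):=\det D$ is well defined, compatible with base change, and multiplicative in exact sequences.

Put $M^*=\Hom_{\rm cts}(M,\mu_{p^\infty})$, and let $\fX(M)$ be the dual of the group of classes in $\rH^1(K^S/K,M^*)$ that are trivial at $S\setminus\{v\}$. Duality gives an exact sequence
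\begin{equation}\label{eq:PT}
0\to\fX(M)\to\coker D\to\bigoplus_{w\in S\setminus\{v\}}\rH^0(K_w,M^*)^\vee\to\rH^0(K,M^*)^\vee\to0.
\end{equation}

If $S\supset\Sigma$ consists of split primes, then $\fX(\bT)=\fX_E$ by Shapiro's lemma, and this fixes the $\Lambda$-module structure of $\fX_E$. For a split prime $w\mid\ell\neq p$ put
\[
\mathcal E_\ell(X)=\det(1-X\,{\rm Frob}_\ell\mid V_{I_\ell}),\qquad\gamma_w=\Psi({\rm Frob}_w),\qquad\mathcal P_w(T)=\mathcal E_\ell(\ell^{-1}\gamma_w).
\]
We use the same notation for other representations. Since $\gamma_w\neq1$, the element $\mathcal P_w(T)$ has $\mu$-invariant zero and generates the characteristic ideal of $\rH^0(K_w,M_E)^\vee$. By Lemma~\ref{lem:local},
\begin{equation}\label{eq:char}
\bigl(\mathcal F_S(\bT)\bigr)=\chr_\Lambda(\fX_E)\prod_{w\in S,\,w\nmid p}\mathcal P_w(T).
\end{equation}

From now on $D$ is the matrix of $C_\Sigma(\bT)$. For $z\in\mathcal H$, evaluation at $z$ maps $\fX_E^\vee$ to $M_E$. We denote its transpose by
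\[
\delta_z\in\Hom_\Lambda(\bT,\fX_E)=\fX_E\otimes_{\Z_p}T,\qquad\text{and put}\qquad u_z=\delta_{(\tau z)^2}=\delta_z+\delta_{{}^\tau z}.
\]
Here we have used the Weil pairing. Both maps are additive in $z$, and $\delta_{{}^gz}=\Psi(g)^{-1}\rho(g)\delta_z$ for $g\in G_K$. Hence
\begin{equation}\label{eq:u}
\gamma^2u_z-u_{{}^{g_0}z}=\nu\delta_z,\qquad u_{{}^{g_1}z}=\rho(\tau)u_z.
\end{equation}
Let $\fX'_E$ be the sum of the images of the $\delta_z$. The dual of $\fX_E/\fX_E'$ lies in $\rH^1(L/K,M_E)$. By Sah's lemma and Lemma~\ref{lem:image},
\begin{equation}\label{eq:Sah}
\text{$\fX_E/\fX'_E$ is killed by $\gamma^2-1$ and by $c-1$, and so is finite.}
\end{equation}

\subsection{Cohomology ramified at a system}

Let $\bH$ be the group of sequences $(z_k)$ in $G_K$ whose limit in $\Gal(K^\Sigma/K)$ lies in $\mathcal H$, and let $\bH_0$ be the subgroup of those with limit $1$. Both are normalized by $G_\Q$.

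Let $\bl$ be a Kolyvagin sequence. At the chosen place above $\ell_k$ fix a Frobenius lift $\varphi_k$, and a lift $\sigma_k$ of a generator of tame inertia that multiplies $\ell_k^{1/p^m}$ by $\zeta_m$ for all $m$. Then $\varphi_\bl=(\varphi_k)\in\tau\bH$ and $\sigma_\bl=(\sigma_k)\in\bH_0$. Both $\ell_k+1$ and $a_{\ell_k}(E)$ tend to $0$ in $\Z_p$.

Let $R=\Lambda/\fP$ with $\fP$ a prime of height at most one, and let $\mathfrak m$ be its maximal ideal. For a system $\bn$ put $\Sigma_k=\Sigma\cup\{\lambda\mid n_k\}$ and
\[
H_\bn(R)=\varprojlim_j\prod_{\mathscr U}\rH^1(K^{\Sigma_k}/K,\bT\otimes R/\mathfrak m^j),\qquad Z_\bn(R)=\ker\bigl(\loc_v:H_\bn(R)\to\rH^1(K_v,\bT\otimes R)\bigr).
\]
For fixed $j$ the groups in the ultraproduct have bounded order, so these limits preserve exact sequences. The module $H_\bn(R)$ increases with $\bn$. We write $\bn\bl$ for $\bn\cup\{\bl\}$.

Evaluating cocycles and passing to the limit, each $y\in H_\bn(R)$ defines a $G_K$-equivariant homomorphism $y:\bH\to\bT\otimes R=R^2$. Define its finite and singular parts at $\bl$ by
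\[
\fin_\bl(y)=y(\varphi_\bl^2),\qquad\sing_\bl(y)=J\rho(\tau)\,y(\sigma_\bl).
\]
As $\bl$ runs over $\bn=\{\bl_1,\dots,\bl_r\}$ we get maps $\fin,\sing:H_\bn(R)\to R^{2r}$. The kernel of $\sing$ is $H_\emptyset(R)=\rH^1(K^\Sigma/K,\bT\otimes R)$. Conjugation by $\tau$ and by $\varphi_\bl$ agree on the abelianization of $\bH$, and $\ell_k\to-1$. Therefore
\begin{equation}\label{eq:tau}
y({}^\tau\varphi_\bl^2)=y(\varphi_\bl^2),\qquad y({}^\tau\sigma_\bl)=-y(\sigma_\bl).
\end{equation}

\begin{prop}\label{prop:model}
Let $z_i$ be the type of $\bl_i$. There are a matrix $U$ over $\Lambda$ and identifications
\[
Z_\bn(R)=\{(x,s)\in R^e\oplus R^{2r}:Dx+Us=0\},
\]
compatible with the maps $\Lambda\to R$, under which $\sing(x,s)=s$. Up to sign, the map $\Lambda^{2r}\to\coker D$ induced by $U$ is
\[
\partial_\bn(s)=\sum_iu_{z_i}\bigl(\rho(\tau)J^{-1}s_i\bigr)\in\fX_E.
\]
\end{prop}

\begin{proof}
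Choose $j(k)\to\infty$ so that the decomposition groups in $G_K$ at the primes dividing $n_k$ act trivially on $M_k=\bT/\mathfrak m^{j(k)}\bT$. The quotient of the local cohomology at such a prime by its unramified part is $M_k[-1]\oplus M_k[-2]$. So there is an exact triangle
\[
C_\Sigma(M_k)\to C_{\Sigma_k}(M_k)\to M_k^r[-1]\oplus M_k^r[-2],
\]
and $C_{\Sigma_k}(M_k)$ is represented by a matrix $\left(\begin{smallmatrix}D&U_k\\0&0\end{smallmatrix}\right)$ in degrees $1$ and $2$. Let $U=\lim U_k$. The limit of the groups $\rH^1(C_{\Sigma_k}(\bT\otimes R/\mathfrak m^j))$ is then the displayed kernel. It is also $Z_\bn(R)$, since $\rH^0(K_v,\bT\otimes R)=0$.

By global duality, the connecting map $M_k^r\to\rH^2(C_\Sigma(M_k))$ is induced by the transpose of the localization of $\rH^1(K^\Sigma/K,M_k^*)$ at $n_k$. This localization is evaluation at the elements $\varphi_{i,k}^2$, which tend to $(\tau z_i)^2$.
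\end{proof}

\begin{lemma}\label{lem:iso}
Let $R=\Z_p[\chi]$ for a character $\chi$ of $\Gamma$ of finite order. For $y,y'\in Z_\bn(R)$ we have
\[
\fin(y)^\top\sing(y')+\fin(y')^\top\sing(y)=0.
\]
\end{lemma}

\begin{proof}
Conjugation by $\tau$ turns $y'$ into a class $y''(g)=\rho(\tau)y'({}^\tau g)$ with values in $T\otimes\chi^{-1}$, trivial at $\bar v$. Apply the reciprocity law to $y\cup y''$ at each finite level and pass to the limit. The terms at $v$ and $\bar v$ vanish. So do those at the other $w\in\Sigma$, because $\rH^1(K_w,T\otimes\chi)$ is finite. By the formula for the tame symbol, the term at $\bl$ is, up to a sign independent of $\bl$,
\[
y(\varphi_\bl^2)^\top J\,y''(\sigma_\bl)-y(\sigma_\bl)^\top J\,y''(\varphi_\bl^2).
\]
By \eqref{eq:tau} and $\det\rho(\tau)=-1$, this is $-\fin_\bl(y)^\top\sing_\bl(y')-\fin_\bl(y')^\top\sing_\bl(y)$.
\end{proof}

\subsection{The \v Cebotarev argument}

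Let $\fP$ have height one, let $R=\Lambda/\fP$, and let $\Bbbk={\rm Frac}(R)$. For a homomorphism $y$ from $\bH$ or $\bH_0$ to an abelian group, put
\[
y^+(z)=y((\tau z)^2)=y(z)+y({}^\tau z).
\]

\begin{lemma}\label{lem:ceb}
\begin{itemize}
\item[(i)] An element of $H_\bn(R)\otimes\Bbbk$ is determined by the homomorphism it defines on $\bH$.
\item[(ii)] Given $z\in\bH$ and finitely many $y\in H_\bn(R)$, there is a Kolyvagin sequence $\bl$ of type $\lim z$, disjoint from any given system, with $\fin_\bl(y)=y^+(z)$ for these $y$.
\end{itemize}
\end{lemma}

\begin{proof}
If $y$ vanishes on $\bH$, then $\sing(y)=0$ and $y$ comes from $\rH^1(L/K,\bT\otimes R)$. This group is killed by $\gamma^2-1$ and $c-1$, one of which is nonzero in $R$. For (ii), represent each $y$ modulo $\mathfrak m^j$ by cocycles $y_{j,k}$. Take increasing finite Galois extensions $F_k/\Q$ containing $K$, with union $\overline\Q$, such that the $y_{j,k}$ with $j\leqslant k$ factor through $\Gal(F_k/K)$. By the \v Cebotarev theorem, infinitely many primes $\ell_k$ have a Frobenius element that agrees with $\tau z_k$ on $F_k$.
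\end{proof}

\begin{lemma}\label{lem:plus}
Let $y,y_1,y_2$ be $G_K$-equivariant homomorphisms from $\bH$, or from $\bH_0$, to $T\otimes\Bbbk(\Psi^{\pm1})$.
\begin{itemize}
\item[(i)] If $y\neq0$, then $y^+\neq0$.
\item[(ii)] If $p\nu\notin\fP$ and $y_1,y_2$ are linearly independent, then so are $y_1^+(z),y_2^+(z)$ for some $z$.
\end{itemize}
\end{lemma}

\begin{proof}
We treat $\Psi$, the case of $\Psi^{-1}$ being the same. We have $y^+({}^{g_0}z)-\gamma^{-2}y^+(z)=\nu y(z)$, which proves (i) for $\fP=(p)$. Next, for $g\in G_{K_\infty}$,
\begin{equation}\label{eq:comm}
y({}^\tau z)=-y(z)\quad\Longrightarrow\quad y^+({}^gz)=[\rho(g),\rho(\tau)]\,\rho(\tau)y(z).
\end{equation}
With Lemma~\ref{lem:image}, this proves (i) in characteristic zero. In (ii), the pairs $(y_1(z),y_2(z))$ span $(T\otimes\Bbbk)^2$ by absolute irreducibility. By the first identity so do the pairs $(y_1^+(z),y_2^+(z))$, and these form a group. A quadratic form that vanishes on a subgroup vanishes on its span, so the determinant does not vanish on all of these pairs.
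\end{proof}

\section{Analytic side}\label{sec:an}

In this section we define the elements $\sL_{E,n}$, express their values through Heegner points, and show that $\mu(\sL_E)=0$.

\subsection{CM points and Serre--Tate expansions}

Write $N=N_0p^b$ with $p\nmid N_0$, and fix an ideal $\mathfrak N$ with $\cO_K/\mathfrak N\simeq\Z/N_0\Z$. Let $n$ be a square-free product of inert primes, $\cO_n$ the order of conductor $n$, and $K[n]$ its ring class field. Put $\mathcal G_n=\Gal(K[np^\infty]/K)$. By \eqref{disc}, the map $a\mapsto\eta_a$ identifies $\Z_p^\times$ with $\Gal(K[np^\infty]/K[n])$.

For $m\geqslant0$ let $x_{n,m}\in X_0(N)(K[np^m])$ be the point $\mathbb C/\mathfrak c\to\mathbb C/\mathfrak c'$ given by the following lattices in $K$. Away from $p$ they are $\cO_n\subset(\mathfrak N\cap\cO_n)^{-1}$. In $K_v\times K_{\bar v}=\Q_p^2$ they are
\[
\mathfrak c_p=\Z_p(1,0)+\Z_p(p^{-m},1),\qquad\mathfrak c'_p=\mathfrak c_p+\Z_p(p^{-b},0).
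\]
The level structure at $p$ is the canonical subgroup, and the connected--\'etale sequence of the $p$-divisible group has extension class $p^{-m}$. So for $\sigma\in\mathcal G_n$, the points $x_{n,m}^\sigma$ have a common ordinary reduction, with canonical lift $x_{n,0}^\sigma$. There is a unique isomorphism $t_\sigma$ over $W$ from its Serre--Tate deformation space to $\widehat{\mathbb G}_m$ such that
\[
t_\sigma(x^\sigma_{n,m})=\zeta_m\quad\text{for all $m$}
\]
(cf.\ \cite[\S3]{CH}). Note that $t_\sigma=t_{\sigma\eta_a}^{\,a}$.

We recall some results of Katz \cite{Ka1,Ka2}. Let $F=\sum b_jq^j$ be a $p$-adic modular form over $W$, viewed as a function on the Igusa tower, and let $\phi:\Z_p\to\Z_p$ be continuous. Then $F|\phi=\sum\phi(j)b_jq^j$ is again such a function. If $F$ has weight zero, then $a\in\Z_p^\times$ sends $F|\phi$ to $F|\phi(a^2\cdot)$. Lift the deformation space to the Igusa tower, and write the expansion of $F$ in $t=t_\sigma$ as $F_\sigma(t)=\int t^a\,d\mu_{F,\sigma}(a)$. Then
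\begin{equation}\label{eq:Katz}
(F|\phi)_\sigma(t)=\int_{\Z_p}\phi(c_\sigma a)\,t^a\,d\mu_{F,\sigma}(a)
\end{equation}
for a constant $c_\sigma\in\Z_p^\times$ depending on the lift.

\subsection{\texorpdfstring{$p$}{p}-adic \texorpdfstring{$L$}{L}-functions and their derivatives}\label{ss:Lp}

For $\ell\mid n$ let $\sigma_\ell$ generate the inertia group at $\ell$ in $\mathcal G_n$, which is cyclic of order $\ell+1$. For the terms of a Kolyvagin sequence we use the generators fixed above. Put $\mathscr D_n=\prod_{\ell\mid n}\sum_{i=1}^\ell i\sigma_\ell^i$. Choose lifts $s$ to $\Gal(K[n]/K)$ of the elements of $\Gal(K[1]/K)$, and write $\sum_ss\mathscr D_n=\sum_\sigma d_n(\sigma)\sigma$ in $\Z[\Gal(K[n]/K)]$.

Let $F$ have weight zero and tame level $\Gamma_0(N_0)$, with $b_j=0$ for $p\mid j$. Then $\mu_{F,\sigma}$ is supported on $\Z_p^\times$, and we define
\begin{equation}\label{eq:defL}
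\sL(F,n)=\sum_{\sigma\in\mathcal G_n/\Z_p^\times}d_n(\sigma)\Psi(\sigma)\int_{\Z_p^\times}\Psi(\eta_a)^{-1}\,d\mu_{F,\sigma}(a)\in\Lur.
\end{equation}
The terms do not depend on the representatives $\sigma$. We write $\sL(F)=\sL(F,1)$. If $f=\sum a_jq^j$ is the newform of $E$, we set
\[
F_E=\sum_{p\nmid j}j^{-1}a_jq^j,\qquad\sL_{E,n}=\sL(F_E,n),\qquad\sL_E=\sL(F_E).
\]
For $p\nmid2N$ and $n=1$ this is the construction of \cite[\S3]{CH} used in \cite{CGLS}.

Fix a parametrization $\pi:X_0(N)\to E$ with $\pi(\infty)=0$ and a N\'eron differential $\omega_E$, and write $\pi^*\omega_E=c_Ef\,dq/q$. Let $\widehat E$ be the formal group of the N\'eron model over $\Z_p$, and $\log$ the logarithm attached to $\omega_E$. Put $P_K={\rm Tr}_{K[1]/K}\,\pi(x_{1,0})$.

\begin{lemma}\label{lem:log}
\begin{itemize}
\item[(i)] Let $\chi$ be a character of $\Gamma$ of conductor $p^m$ with $m\geqslant2$, and put $P_n=\pi(x_{n,m})-\pi(x_{n,0})$. All conjugates of $P_n$ over $K$ lie in $\widehat E$, and
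\[
\sum_{\sigma\in\Gal(K[np^m]/K)}d_n(\sigma)\chi(\sigma)\log P_n^\sigma=c_E\,\mathfrak g(\chi)\,\sL_{E,n}(\chi),\qquad\mathfrak g(\chi)=\sum_{a\in(\Z/p^m)^\times}\chi(\eta_a)\zeta_m^a\neq0.
\]
\item[(ii)] At the trivial character, $c_E\,\sL_E(\mathbf 1)=p^{-1}\#\tilde E_{\rm ns}(\F_p)\cdot\log P_K$.
\end{itemize}
\end{lemma}

\begin{proof}
Remove from the Katz--Mazur model of $X_0(N)$ over $\Z_p$ the components of the special fibre not containing $\infty$. What remains is smooth, and its completion at the reduction of $x^\sigma_{n,0}$ is the deformation space. By the N\'eron property $\pi$ extends to this scheme. So $\pi(t)-\pi(1)$ lies in $\widehat E$, and $l(t)=\log\pi(t)$ is analytic on the open disc, with differential $c_Ef\,dq/q$. By \eqref{eq:Katz}, the two sides of
\begin{equation}\label{eq:prim}
c_E\,(F_E)_\sigma(t)=l(t)-\frac1p\sum_{\zeta^p=1}l(\zeta t)
\end{equation}
have the same differential. Both are killed by summing over the translates $\zeta t$, so they are equal.

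The point $x_{n,m}^{\sigma\eta_a}$ has coordinate $t_\sigma=\zeta_m^a$. Evaluate \eqref{eq:prim} there, multiply by $\chi(\eta_a)$, and sum over $a$. The last term depends only on $a$ modulo $p^{m-1}$, so it contributes zero, as does the constant $l(1)$. The left side gives $c_E\mathfrak g(\chi)\int\chi(\eta_a)^{-1}d\mu_{F_E,\sigma}$. This proves (i).

For (ii), take $n=1$ and $t=1$. Let $x'$ be the quotient of $x^\sigma_{1,0}$ by its canonical subgroup of order $p$, and let $x''$ be the same quotient of $x'$. Both are conjugates of $x_{1,0}$. The points with $t^p=1$ are the quotients of $x'$ by its other subgroups of order $p$. They form the divisor $U_px'$ if $p\mid N$, and $T_px'-x''$ otherwise. Summing over $\sigma$ gives the factor $1-a_p/p$, respectively $1-a_p/p+1/p$.
\end{proof}

\subsection{The analytic \texorpdfstring{$\mu$}{mu}-invariant}

\begin{theorem}\label{thm:mu}
The element $\sL_E$ is not divisible by $p$.
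\end{theorem}

\begin{proof}
Write $F=F_E$, and let $\Delta=\ker(\mathcal G_1\to\Gamma)$ be the torsion subgroup. For an ideal $\mathfrak a$ prime to $p$, let $[\mathfrak a]\in\mathcal G_1$ be its Artin symbol. For principal ideals $[(\alpha)]=\eta_{\bar\alpha/\alpha}$. So $[\mathfrak a]=1$ if and only if $\mathfrak a$ has a rational generator, and $[\mathfrak a]\in\Delta$ if and only if $\mathfrak a=\bar{\mathfrak a}$. The Artin symbols in $\Delta$ thus form the subgroup $\Delta_0$ consisting of the distinct elements $[\mathfrak d]$ with $\mathfrak d\mid\sqrt{D_K}$.

For $\sigma\in\mathcal G_1$ let $\mathcal A_\sigma$ be the deformation over $\overline\F_p[[t-1]]$ with $t_\sigma=t$. Lifting the $\mathfrak N\sqrt{D_K}$-torsion of its special fibre makes it a point of $X_0(N_0|D_K|)$. Division by the lift of the $\mathfrak a$-torsion is an isomorphism of Serre--Tate groups taking $x_{1,m}^\sigma$ to $x_{1,m}^{\sigma[\mathfrak a]}$. Hence
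\begin{equation}\label{eq:isog}
\mathcal A_{\sigma[\mathfrak a]}=\mathcal A_\sigma/(\text{the lift of the $\mathfrak a$-torsion}).
\end{equation}
It follows that $\sum_{\delta\in\Delta_0}F_{\sigma\delta}(t)$ reduces to $F^*(\mathcal A_\sigma)$, where $F^*=\sum_{d\mid D_K}F(q^d)$. The coefficient of $q$ in $F^*$ is $1$, and $X_0(N_0|D_K|)$ is irreducible over $\overline\F_p$. So $F^*(\mathcal A_\sigma)\neq0$.

Let $\delta_1,\delta_2,\dots$ represent $\Delta/\Delta_0$, put $\mathcal A_j=\mathcal A_{\delta_j}$, and write $F^*(\mathcal A_j)=\int t^ad\mu_j$ with $0\neq\mu_j\in\overline\F_p[[\Z_p^\times]]$. Suppose that $p\mid\sL_E$. The element $\sum_\sigma\sigma\int\eta_a^{-1}d\mu_{F,\sigma}$ of $W[[\mathcal G_1]]$ lifts $\sL_E$, so its product with $\sum_{\delta\in\Delta}\delta$ is divisible by $p$. Restricting this product to the subgroup $\Z_p^\times$ gives $\sum_j\mu_j=0$.

Lift $\mathcal A_j$ to a point $\tilde{\mathcal A}_j$ of the Igusa tower. By \eqref{eq:Katz}, for every locally constant $\phi:\Z_p^\times\to\F_p$,
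\[
\sum_j\bigl(F^*|\phi(c_{\delta_j}^{-1}\cdot)\bigr)(\tilde{\mathcal A}_j)=0.
\]
Let $\mathcal K\subset\overline\F_p((t-1))$ be a finitely generated field over which the $\mathcal A_j$ are defined. An element $g\in G_{\mathcal K}$ moves $\tilde{\mathcal A}_j$ by some $\psi_j(g)\in\Z_p^\times$, and up to inversion $\psi_j$ is the character on the \'etale $p$-adic Tate module of $\mathcal A_j$. The functions $F^*|\phi$ are defined over $\F_p$. Applying $g$ to the last identity and then setting $t=1$, we obtain
\[
\sum_j\langle\psi_j(g)^2\rangle\,\mu_j=0\qquad(g\in G_{\mathcal K}),
\]
where $\langle a\rangle$ is the Dirac measure at $a$. Pass to a finite extension of $\mathcal K$ over which all the $\psi_j$ take values in $1+2p\Z_p$. The ring $\overline\F_p[[\Z_p^\times]]$ is free over the domain $\overline\F_p[[1+2p\Z_p]]$. By linear independence of characters, $\psi_i=\psi_j$ for some $i\neq j$.

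On a model of $\mathcal K$, the curves $\mathcal A_i$ and $\mathcal A_j$ then have the same unit root of Frobenius, and so the same trace, at every closed point. By Tate's isogeny conjecture over finitely generated fields, a theorem of Zarhin and Mori (see \cite{Za}), they are isogenous. Write $\delta_j[\mathfrak a]=\delta_i\eta_a$. By \eqref{eq:isog}, the deformations with $t_{\delta_i}=t$ and $t_{\delta_i}=t^a$ are geometrically isogenous. An isogeny between them specializes to a nonzero $\alpha\in\cO_K$, and the Serre--Tate lifting criterion gives $a^{\pm1}=\alpha/\bar\alpha$. After dividing by a power of $p$, the element $\alpha$ is prime to $p$. So $\eta_a$ is an Artin symbol, and $\delta_i\delta_j^{-1}\in\Delta_0$. This is a contradiction.
\end{proof}

\section{A Kolyvagin system argument}\label{sec:Kol}

We now prove \eqref{eq:intro-Pf}. Let $\chi$ be a character of $\Gamma$ of conductor $p^m$ with
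\begin{equation}\label{eq:chi}
m\geqslant2,\qquad\chi(\nu)\neq0,\qquad\sL_E(\chi)\neq0.
\end{equation}
By Theorem~\ref{thm:mu}, all but finitely many characters of finite order qualify. Put $R=\Z_p[\chi]$ and $\Bbbk=\Q_p(\chi)$. In this section $H_\bn$ and $Z_\bn$ stand for $H_\bn(R)\otimes\Bbbk$ and $Z_\bn(R)\otimes\Bbbk$.

\subsection{Derived Heegner classes}

\begin{prop}\label{prop:KS}
There are classes $\kappa_\bn\in H_\bn$, one for each system, such that $\loc_v\kappa_\emptyset\neq0$ and:
\begin{itemize}
\item[(K1)] $\fin(\kappa_\bn)=0$, and $\sing_\bl(\kappa_{\bn\bl})=J\fin_\bl(\kappa_\bn)$ whenever $\bl\notin\bn$ and $\bn\bl$ is a system;
\item[(K2)] $\loc_v\kappa_\bn=\lambda_\bn\loc_v\kappa_\emptyset$ for some $\lambda_\bn\in\Bbbk$.
\end{itemize}
Moreover, $\lim_k\sL_{E,n_k}(\chi)=\lambda_\bn\,\sL_E(\chi)$.
\end{prop}

\begin{proof}
The points $P_n$ of Lemma~\ref{lem:log} satisfy the usual relations \cite[Prop.~3.7]{Gr}: the trace of $P_{n\ell}$ to $K[np^m]$ is $a_\ell P_n$, and $P_{n\ell}\equiv{\rm Frob}_\ell P_n$ modulo each prime above $\ell$. Fix an integer $h\geqslant1$ killing the torsion of $E$ over all ring class fields. It exists because an inert prime has residue degree two in all of them.

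Let $M$ be a power of $p$ with $2M\mid\ell+1$ and $M\mid a_\ell$ for all $\ell\mid n$, and put $P'=\mathscr D_nP_n$. We have $(\sigma_\ell-1)\mathscr D_\ell=\ell+1-{\rm Tr}_\ell$. So for $g\in G_{K[p^m]}$ we can write $(g-1)P'=MS_g$, with $S_g$ in the span of the conjugates of the $P_d$, $d\mid n$. The point $hS_g$ does not depend on the choice, and
\[
c_n(g)=h(g-1)(P'/M)-hS_g
\]
is a cocycle with values in $E[M]$, unramified outside $nNp$. Corestrict it to $\rH^1(K,(T\otimes\chi)/M)$. Taking $n=n_k$ and letting $M$ grow defines $\kappa_\bn$. The restriction of the corestriction to $K[p^m]$ is a sum, weighted by $\chi$, of the cocycles attached to conjugates of $P'$. The following computations apply equally to each conjugate.

Let $\varphi$ be a Frobenius lift at an inert prime $\ell$; then $\varphi^2$ fixes every ring class field. Denote reduction at $\ell$ by a tilde. If $\ell\mid n$, then $\tilde P'\in\frac{\ell(\ell+1)}2\tilde E(\F_{\ell^2})$, and so $c_n(\varphi^2)=0$. If $\ell\nmid n$ and $\ell$ satisfies the same congruences, the relations above and $\varphi^2-a_\ell\varphi+\ell=0$ give
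\[
\tilde c_{n\ell}(\sigma_\ell)=h\Bigl(\frac{a_\ell}M-\frac{\ell+1}M\varphi\Bigr)\tilde P',\qquad\tilde c_n(\varphi^2)=h\Bigl(\frac{a_\ell}M\varphi-\frac{\ell+1}M\Bigr)\tilde P'.
\]
Thus $\varphi\,c_{n\ell}(\sigma_\ell)=c_n(\varphi^2)$. This proves (K1).

Let $F_v\subset F_v'$ be the completions of $K[p^m]\subset K[np^m]$ at the fixed place above $v$. The extension is unramified, so $\rH^1(F_v'/F_v,\widehat E)=0$. As $S_g\in\widehat E(F_v')$, there is $S\in\widehat E(F_v')$ with $hS_g=(g-1)S$ on $G_{F_v}$. Then $P''=hP'-MS$ lies in $\widehat E(F_v)$, and $c_n$ restricts to its Kummer class. The logarithm is bounded on $\widehat E(F_v^{\rm ur})$, so $\log P''-h\log P'$ tends to $0$ as $M$ grows, uniformly in $n$.

Now pass to the limit in the compact group $\widehat E(F_v)\otimes R$. We find that $\loc_v\kappa_\bn$ lies in the one-dimensional $\Bbbk$-space $(\widehat E(F_v)\otimes\Bbbk(\chi))^{G_{K_v}}$. By Lemma~\ref{lem:log}(i) its logarithm is $hc_E\mathfrak g(\chi)\lim_k\sL_{E,n_k}(\chi)$. The remaining assertions follow.
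\end{proof}

\subsection{The Pfaffian formula}

\begin{lemma}\label{lem:rigid}
\begin{itemize}
\item[(i)] $Z_\emptyset=0$. Hence $\det D(\chi)\neq0$, and $\sing:Z_\bn\to\Bbbk^{2r}$ is an isomorphism.
\item[(ii)] Let $\kappa'_\bn\in H_\bn$ satisfy {\rm(K1)}, with $\loc_v\kappa'_\bn\in\Bbbk\loc_v\kappa_\emptyset$ for all $\bn$. If $\kappa'_\emptyset=0$, then all $\kappa'_\bn$ vanish.
\end{itemize}
\end{lemma}

\begin{proof}
A nonzero $y\in Z_\bn$ is independent of $\kappa_\emptyset$, as one sees at $v$. By Lemmas~\ref{lem:ceb} and~\ref{lem:plus}(ii), there is then a further sequence $\bl$ with
\begin{equation}\label{eq:indep}
\fin_\bl(y)^\top J\fin_\bl(\kappa_\emptyset)\neq0.
\end{equation}
For $\bn=\emptyset$ this contradicts Lemma~\ref{lem:iso}, applied to $y$ and $\kappa_\bl-\lambda_\bl\kappa_\emptyset$. So $Z_\emptyset=0$, and the rest of (i) follows from Proposition~\ref{prop:model}.

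For (ii), let $\bn$ be of the smallest size $r\geqslant1$ with $\kappa'_\bn\neq0$. Every class $\kappa'$ indexed by a system of size $r$ has no singular part, so by (i) it is a multiple of $\kappa_\emptyset$. In particular $\kappa'_\bn=a\kappa_\emptyset$ with $a\neq0$, and by (K1) the finite parts of $\kappa_\emptyset$ at $\bn$ vanish. Take $0\neq y\in Z_\bn$ and $\bl$ as in \eqref{eq:indep}, and choose $a'$ with $y'=\kappa'_{\bn\bl}-a'\kappa_\emptyset\in Z_{\bn\bl}$. By (K1) and what precedes, the finite and singular parts of $y'$ at $\bn$ all vanish, and $\sing_\bl(y')=aJ\fin_\bl(\kappa_\emptyset)$. Lemma~\ref{lem:iso} for $y$ and $y'$ again contradicts \eqref{eq:indep}.
\end{proof}

It follows that $\det D\neq0$. So $\coker D$ is torsion of projective dimension at most one, and its submodule $\fX_E$ is torsion with no nonzero finite submodule. By Proposition~\ref{prop:model}, $\sing$ identifies $Z_\bn(\Lambda)$ with $\ker\partial_\bn\supset(\det D)\Lambda^{2r}$. We define $B_\bn\in(\det D)^{-1}M_{2r}(\Lambda)$ by
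\[
\fin(y)=B_\bn\sing(y)\qquad(y\in Z_\bn(\Lambda)).
\]
For $\chi$ as in \eqref{eq:chi}, the same relation holds on $Z_\bn$ with the matrix $B_\bn(\chi)$, which is alternating by Lemma~\ref{lem:iso}. Hence $B_\bn$ is alternating. The matrix of a subsystem is the corresponding principal submatrix.

\begin{theorem}\label{thm:Pf}
For every system $\bn$, the limit $\sL_E(\bn)$ exists in $\Lur$ and equals $\Pf(B_\bn)\sL_E$.
\end{theorem}

\begin{proof}
Fix $\chi$, and write $B=B_\bn(\chi)$ and $\xi=\fin(\kappa_\emptyset)\in\Bbbk^{2r}$. The expression $\Pf(B)B^{-1}$ is a polynomial in the entries of $B$. So we may define
\[
\kappa_\bn^{\rm Pf}=\Pf(B)\kappa_\emptyset+y,\qquad\text{where $y\in Z_\bn$ has $\sing(y)=-\Pf(B)B^{-1}\xi$.}
\]
Then $\fin(\kappa^{\rm Pf}_\bn)=0$. The other half of (K1) is a polynomial identity in $\xi$, $\xi_\bl=\fin_\bl(\kappa_\emptyset)$, and the entries of
\[
B'=B_{\bn\bl}(\chi)=\begin{pmatrix}B&C\\-C^\top&B''\end{pmatrix}.
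\]
To check it we may assume that $B$ and $B'$ are invertible. The Schur complement $B''+C^\top B^{-1}C$ is alternating of size two, and so equals $\Pf(B')\Pf(B)^{-1}J$. Therefore
\[
\sing_\bl(\kappa^{\rm Pf}_{\bn\bl})=-\Pf(B)\,J^{-1}(\xi_\bl+C^\top B^{-1}\xi)=J\fin_\bl(\kappa_\bn^{\rm Pf}).
\]
Lemma~\ref{lem:rigid}(ii) now gives $\kappa_\bn=\kappa_\bn^{\rm Pf}$, whence $\lambda_\bn=\Pf(B_\bn(\chi))$.

The ring $W^*=\varprojlim_j\prod_{\mathscr U}W/p^j$ is a complete discrete valuation ring, unramified over $W$. The sequence $(\sL_{E,n_k})$ defines, coefficient by coefficient, an element of $W^*[[\gamma-1]]$. By Proposition~\ref{prop:KS} this element agrees with $\Pf(B_\bn)\sL_E$ at infinitely many $\chi$, so the two are equal by Weierstrass preparation. By faithful flatness it lies in $\Lur$, and it is then the limit of the sequence.
\end{proof}

\section{Proof of Theorems~\ref{thm:B} and~\ref{thm:C} and Corollary~\ref{cor:D}}\label{sec:BCD}

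\subsection{Preliminaries}\label{ss:pair}

Fix a height one prime $\fP$ of $\Lambda$. Put $A=\Lambda_\fP$, $\Bbbk=A/\fP A$, and $X=(\fX_E)_\fP$. Let $X_\bn$ be the image of $\partial_\bn:A^{2r}\to X$, and let $Z_\bn$ now denote $Z_\bn(\Lambda)_\fP=\ker\partial_\bn$. Elements of $Z_\bn\otimes\Bbbk$ define homomorphisms $\bH\to\bT\otimes\Bbbk$.

\begin{prop}\label{prop:pair}
The images of the $u_z$ generate $X$. There is a non-degenerate alternating pairing $X\times X\to Q/A$ such that, for every system $\bn$,
\[
s^\top B_\bn s'\equiv\langle\partial_\bn s,\partial_\bn s'\rangle\pmod A\qquad(s,s'\in A^{2r}).
\]
\end{prop}

\begin{proof}
If $\xi$ is a nonzero linear form on $X\otimes\Bbbk$, then $z\mapsto(\xi\otimes1)\delta_z$ is nonzero by \eqref{eq:Sah}. By Lemma~\ref{lem:plus}(i), so is $z\mapsto(\xi\otimes1)u_z$. This is the first claim.

Call $\bn$ \emph{large} if $X_\bn=X$ and $\fin$ is injective on $Z_\emptyset(\Lambda/\fP)\otimes\Bbbk$. By the first claim and Lemmas~\ref{lem:ceb} and~\ref{lem:plus}(i), there are large systems disjoint from any given ones. Let $\bn$ be large. By Proposition~\ref{prop:model}, $Z_\bn$ is a direct summand of $A^e\oplus A^{2r}$, so $Z_\bn\otimes\Bbbk$ embeds in $Z_\bn(\Lambda/\fP)\otimes\Bbbk$. On the latter, $(\fin,\sing)$ is injective. Hence $Z_\bn$ is a direct summand of $A^{2r}\oplus A^{2r}$, which means that
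\[
\ker\partial_\bn=\{s\in A^{2r}:B_\bn s\in A^{2r}\}.
\]
Thus $B_\bn$ induces a non-degenerate pairing on $X$. It is unchanged when $\bn$ is enlarged, so it does not depend on $\bn$. Finally, every system is contained in a large one.
\end{proof}

In particular $X\simeq\bigoplus_j(A/\fP^{d_j})^2$ with $d_1\geqslant d_2\geqslant\cdots\geqslant0$. In a suitable basis of $A^{2r}$, the alternating form $B_\bn$ is block diagonal with blocks $b_1J,\dots,b_rJ$, where $b_j\in Q$. By the proposition,
\begin{equation}\label{eq:normal}
\ord_\fP\Pf(B_\bn)=\sum_j\ord_\fP b_j,\qquad X_\bn/(X_\bn\cap X_\bn^\perp)\simeq\bigoplus_{b_j\notin A}(A/b_j^{-1})^2.
\end{equation}
Let $\mathsf q(u)=-\langle u(e_1),u(e_2)\rangle$, a quadratic form on $\Hom_\Lambda(\bT,X)=X\otimes T$. Since $\rho(\tau)J^{-1}$ has determinant $-1$, Theorem~\ref{thm:Pf} gives
\begin{equation}\label{eq:beta}
\sL_E(\bl)/\sL_E\equiv\mathsf q(u_z)\pmod A\qquad\text{for $\bl$ of type $z$}.
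\end{equation}
As $Q/\Lambda$ embeds in $\prod_\fP Q/\Lambda_\fP$, this shows that $\beta(z)$ is well defined.

\subsection{The algebraic \texorpdfstring{$\mu$}{mu}-invariant}

\begin{prop}\label{prop:mu}
We have $\mu(\fX_E)=0$. Hence $\fX_E$ is free of finite rank over $\Z_p$.
\end{prop}

\begin{proof}
Take $\fP=(p)$. By Theorems~\ref{thm:mu} and~\ref{thm:Pf}, $\Pf(B_\bn)\in A$ for every $\bn$.

Suppose first that $E[p]$ is absolutely irreducible. Since $\nu\in A^\times$, the $u_z$ and the $\delta_z$ span the same submodule of $X\otimes T$, by \eqref{eq:u}. It is stable under $\rho(G_K)$, which spans $\End(T)$, so it is all of $X\otimes T$ by \eqref{eq:Sah}. By \eqref{eq:beta}, $\mathsf q$ vanishes on the group of the $u_z$, and so on $X\otimes T$. Thus $X=0$.

Otherwise, there are a finite extension $\cO$ of $\Z_p$, with uniformizer $\varpi$, and a stable lattice $T'\subset V\otimes\cO$ whose reduction is a direct sum of characters $\phi_1\oplus\phi_2$. Indeed, after an unramified extension choose a basis $e'_1,e'_2$ in which $\rho$ is upper triangular modulo $p$, and replace $e_2'$ by $\sqrt p\,e_2'$. By \eqref{eq:char}, the vanishing of $\mu$ is equivalent to that of the $\mu$-invariant of $\mathcal F_\Sigma$, and so depends only on the semisimplified reduction. The constructions of \S\ref{sec:alg} and \S\ref{ss:pair} apply without change to $T'$ over $\cO[[\Gamma]]$. A change of basis by $G$ replaces each $2\times2$ block $C$ of $B_\bn$ by $(\det G)\,G^{-1}C(G^{-1})^\top$, which preserves the Pfaffian. So we may work with $T'$ and $\fP=(\varpi)$.

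By \eqref{eq:PT} we now have $X\otimes\Bbbk=X_1\oplus X_2$ with $X_i=\rH^2(C_\Sigma(\Bbbk(\phi_i\Psi)))$. The elements $u_z(e_i')$ lie in $X_i$, and they span it by Proposition~\ref{prop:pair}. Over $\Bbbk$ the local cohomology at the primes of $\Sigma$ away from $p$ vanishes. So $X_1$ is dual to the group of classes in $\rH^1(K^\Sigma/K,\Bbbk(\phi_2\Psi^{-1}))$ trivial at $\bar v$. Conjugation by $\tau$ identifies this group with $\rH^1(C_\Sigma(\Bbbk(\phi_2\Psi)))$. Hence $X_1$ and $X_2$ have the same dimension $r$.

A group is not the union of two proper subgroups. We can therefore choose $z_1,\dots,z_r$ successively so that the $u_{z_j}(e_i')$ form a basis of $X_i$ for both $i$. For a system $\bn$ with these types, $X_\bn=X$ needs $2r$ generators, so \eqref{eq:normal} shows that no $b_j$ lies in $A$. As $\Pf(B_\bn)\in A$, we get $r=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}

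From now on $\fP\neq(p)$. The next lemma shows that sequences of weight zero suffice to remove the blocks with $b_j\in\fP A$.

\begin{lemma}\label{lem:zero}
If the pairing is non-degenerate on $X_\bn$, then by adding to $\bn$ sequences of weight zero we can arrange that $\ord_\fP\Pf(B_\bn)=-\frac12{\rm length}_A(X_\bn)$.
\end{lemma}

\begin{proof}
For $\bl$ of weight zero we have $\partial_\bl=0$, so $X_{\bn\bl}=X_\bn$ and the sequence
\begin{equation}\label{eq:split}
0\to Z_\bn\to Z_{\bn\bl}\xrightarrow{\sing_\bl}A^2\to0
\end{equation}
is exact. By non-degeneracy, $Z_\bn=\{s\in A^{2r}:B_\bn s\in A^{2r}\}$. Put
\[
Y_\bn=\ker\bigl(\fin:Z_\bn\otimes\Bbbk\to\Bbbk^{2r}\bigr).
\]
The block form shows that $\dim Y_\bn=2\,\#\{j:b_j\in\fP A\}$ and that $\sing$ is injective on $Y_\bn$. In particular, elements of $Y_\bn$ are determined by their restrictions to $\bH_0$. Add sequences of weight zero until $d=\dim Y_\bn$ is as small as possible. By \eqref{eq:normal} we must show that $d=0$, so suppose that $d\geqslant2$.

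Let $\bl$ be a further sequence of weight zero. By \eqref{eq:split},
\[
\ker(\fin_\bl|Y_\bn)=Y_\bn\cap Y_{\bn\bl}=\ker(\sing_\bl|Y_{\bn\bl}).
\]
Since $B_{\bn\bl}$ is alternating, $\fin_\bl(Y_\bn)$ and $\sing_\bl(Y_{\bn\bl})$ are orthogonal in $\Bbbk^2$. By minimality, $\fin_\bl$ has rank at most one on $Y_\bn$. If the rank is one, then $\sing_\bl$ has rank one on $Y_{\bn\bl}$, and $\dim Y_{\bn\bl}=d$.

By Lemma~\ref{lem:ceb}(ii), the linear maps $y\mapsto y^+(z)$ on $Y_\bn$, for $z\in\bH_0$, all have rank at most one. They form a group, so any two nonzero ones have the same kernel or the same image. By Lemma~\ref{lem:plus}(i) their kernels have zero intersection, and hence are not all equal. Therefore they all take values in one line $\Pi\subset\Bbbk^2$.

Choose $\bl$ with $\fin_\bl(Y_\bn)=\Pi$. Then $Y_{\bn\bl}$ is again of minimal dimension and meets $Y_\bn$ non-trivially, so it gives the same line $\Pi$. Take $y\in Y_{\bn\bl}$ with $\sing_\bl(y)\neq0$. By orthogonality, $\rho(\tau)y(\sigma_\bl)$ spans $\Pi$. By \eqref{eq:tau} and \eqref{eq:comm},
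\[
[\rho(g),\rho(\tau)]\,\rho(\tau)y(\sigma_\bl)=y^+({}^g\sigma_\bl)\in\Pi\qquad(g\in G_{K_\infty}).
\]
This contradicts Lemma~\ref{lem:image}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By Theorems~\ref{thm:mu} and~\ref{thm:Pf} and Proposition~\ref{prop:mu}, it remains to prove that, for $\fP\neq(p)$ and $i\geqslant0$,
\begin{equation}\label{eq:min}
\min\{\ord_\fP\Pf(B_\bn):\text{$\bn$ has weight at most $2i$}\}=-(d_1+\dots+d_i).
\end{equation}

If $z=z_0({}^{g_1}z_0)^{\pm1}$, then $u_z=(1\pm\rho(\tau))u_{z_0}$ by \eqref{eq:u}, so the image of $u_z$ is cyclic. Thus for $\bn$ of weight at most $2i$, the module $X_\bn$ is generated by $2i$ elements, and so has length at most $2(d_1+\dots+d_i)$. By \eqref{eq:normal}, the left side of \eqref{eq:min} is at least the right side.

For the converse, choose a generator of each of these cyclic images, and let $\mathcal S$ be the resulting set. Since $2\in A^\times$, it generates $X$ by Proposition~\ref{prop:pair}. Suppose that $2j$ elements of $\mathcal S$ generate a non-degenerate submodule $X_j\simeq\bigoplus_{k\leqslant j}(A/\fP^{d_k})^2$. Then $X=X_j\oplus X_j^\perp$, and $X_j^\perp$ is non-degenerate of exponent $\fP^{d_{j+1}}$. It is generated by the projection of $\mathcal S$, so two of these projections pair to an element of exact order $\fP^{d_{j+1}}$. Adjoining the corresponding elements of $\mathcal S$ gives a module $X_{j+1}$ of the same kind. After $i$ steps we have a system of weight at most $2i$ for which $X_\bn$ is non-degenerate of length $2(d_1+\dots+d_i)$. Lemma~\ref{lem:zero} concludes the proof.
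\end{proof}

\subsection{The isomorphism class}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $(\;,\;)$ be the polarization of $\mathsf q$. Taking all $\fP$ together, it is a pairing on $\fX_E\otimes T$ with values in $\prod_\fP Q/\Lambda_\fP$. By \eqref{eq:beta} and \eqref{eq:u},
\[
\Phi_z(g,z')=\bigl(\rho(g)\,\nu\delta_z,\;u_{z'}\bigr).
\]
Suppose that $\xi\in\fX_E\otimes T$ satisfies $(\rho(g)\xi,u_{z'})=0$ for all $g\in G_{K_\infty}$ and $z'\in\mathcal H$. The $\rho(g)$ span $\End(V)$. So at each $\fP\neq(p)$, both components of $\xi$ are orthogonal to the images of all the $u_{z'}$, and they vanish by Proposition~\ref{prop:pair}. As $\fX_E$ is $\Z_p$-free, $\xi=0$.

Hence $\mathfrak Y$ is isomorphic, equivariantly for $G_{K_\infty}$, to the $\Lambda$-span of the $\nu\delta_z$ in $\fX_E\otimes T$. By \eqref{eq:Sah}, $\mathfrak Y\otimes\Q_p=\nu\fX_E\otimes V$. The contraction map
\[
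\bigl(\mathfrak Y\otimes\Hom(T,\Z_p)\bigr)_{G_{K_\infty}}\to\fX_E
\]
has image $\nu\fX_E'$, and it is injective after inverting $p$ by Schur's lemma. So $\fX_E^{\rm an}\simeq\nu\fX_E'$, and the first assertion follows from \eqref{eq:Sah}. If there is a scalar $c\not\equiv1\pmod p$, then $p$ is odd and $c\in\rho(G_{K_\infty})$, so \eqref{eq:Sah} gives $\fX'_E=\fX_E$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
Under \eqref{Eis} the reduction at $p$ is ordinary, so we may label the characters with $\phi$ unramified at $p$. Choose $g\in G_{\Q_p}$ with $\phi(g)\neq1$, and multiply it by an element of inertia so that $\omega(g)=\phi(g)^2$. Then $\rho(g)^{p^k}$ tends to a scalar that is not congruent to $1$. So $\fX_E^{\rm an}\simeq\nu\fX_E$.

By \eqref{Sel} and \cite[Cor.~D and the proof of Thm.~5.2.1]{CGLS}, the point $P_K$ has infinite order. Thus $\sL_E(\mathbf 1)\neq0$ by Lemma~\ref{lem:log}(ii). By Theorem~\ref{thm:B}, multiplication by $\nu$ is then injective on $\fX_E$.
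\end{proof}

\section{Proof of Theorem~\ref{thm:E}}\label{sec:E}

\subsection{Preliminaries}

\subsubsection{Eisenstein series}

Let $\phi_0$ be a Dirichlet character of order prime to $p$ whose conductor divides a power of $N_0$, and let $k\geqslant2$. Put $\vartheta=\phi_0\epsilon^{1-k}$ and
\[
F_\vartheta=\sum_{\substack{i,j\geqslant1\\p\nmid ij}}\phi_0(i)\phi_0^{-1}(j)\,i^{-k}j^{k-1}q^{ij},\qquad T_\vartheta=\vartheta\oplus\vartheta^{-1}\epsilon.
\]
Thus $F_\vartheta$ comes from an Eisenstein series of weight $2k$ and trivial character by $p$-depletion and $(q\,d/dq)^{-k}$. We need the following two known facts, in both cases only up to units of $\Lur[1/p]$.

First, $\sL(F_\vartheta)$ is the anticyclotomic restriction of the Katz $p$-adic $L$-function of $\vartheta$ (see \cite{Ka1} and \cite[Prop.~37]{Kr}). By the functional equation, it is also that of $\vartheta^{-1}\epsilon$. Second, for $\theta=\vartheta$ or $\vartheta^{-1}\epsilon$, the Katz $p$-adic $L$-function of $\theta$ generates the characteristic ideal of $\fX(\theta\otimes\Lambda_K)$, where $\Lambda_K$ is the Iwasawa algebra of the $\Z_p^2$-extension of $K$. This is the main conjecture for $K$, proved by Rubin \cite{Ru} and for all $p$ by Johnson-Leung--Kings \cite{JK}; see \cite[Ch.~III]{dS} for the passage from elliptic units to $p$-adic $L$-functions.

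Over $\Lambda_K$, the term at $\bar v$ and the last term of \eqref{eq:PT} are pseudo-null. Since $\mathcal F_S$ commutes with base change, the pair $(F,T')=(F_\vartheta,T_\vartheta)$ therefore satisfies
\begin{equation}\label{eq:MC}
\bigl(\mathcal F_S(T'\otimes\Lambda(\Psi))\bigr)=\Bigl(\sL(F)^2\prod_{w\in S,\,w\nmid p}\mathcal P_w(T')\Bigr)\quad\text{in $\Lur[1/p]$}
\end{equation}
for every finite set $S\supset\Sigma$ of split primes. For $(F_E,T)$, this equality is Conjecture~\ref{conj} with $p$ inverted, by \eqref{eq:char}.

\subsubsection{Congruences}

\begin{lemma}\label{lem:cong}
Let $(F,T')$ be $(F_\vartheta,T_\vartheta)$, or $(F_{E'},T_pE')$ for an elliptic curve $E'/\Q$ satisfying \eqref{Heeg} and Conjecture~\ref{conj}. If $T'$ and $T$ have the same semisimplified reduction over $\overline\F_p$, then Conjecture~\ref{conj} holds for $E$.
\end{lemma}

\begin{proof}
Let $S$ be the set of primes of $K$ dividing $p$ or one of the two levels, so that \eqref{eq:MC} holds for $(F,T')$. Let $F^S$ be obtained from $F$ by deleting the terms whose exponent is not prime to $S$. We enlarge the tame level and the ideal $\mathfrak N$ as necessary.

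For $w\mid\mathfrak N$ above $\ell$, we have $\sL(F(q^\ell))=\gamma_w^{-1}\sL(F)$, as in \eqref{eq:isog}. Hence $\sL(F^S)=\sL(F)\prod_{w\mid\mathfrak N}\mathcal P_{\bar w}(T')$. The elements $\mathcal P_w$ and $\mathcal P_{\bar w}$ are exchanged by $\gamma\mapsto\gamma^{-1}$. So \eqref{eq:MC} implies
\[
\lambda\bigl(\mathcal F_S(T'\otimes\Lambda(\Psi))\bigr)=2\lambda\bigl(\sL(F^S)\bigr).
\]

Modulo $p$ we have $\sL(F^S)\equiv\sL(F_E^S)$ by the $q$-expansion principle, and $\mathcal F_S(T'\otimes\Lambda(\Psi))\equiv\mathcal F_S(\bT)$ up to a unit by \S\ref{ss:complex}. These reductions are nonzero by Theorem~\ref{thm:B}. The displayed equality therefore holds for $(F_E,T)$, and by \eqref{eq:char} it says that $\lambda(\fX_E)=\lambda(\mathcal L_E)$. So the divisibility in Theorem~\ref{thm:B} is an equality.
\end{proof}

\subsubsection{The Birch--Swinnerton-Dyer formula}

\begin{theorem}[OpenAI \cite{OAI}]\label{thm:OAI}
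Let $E'/\Q$ be an elliptic curve such that $\Sel_{p^\infty}(E'/\Q)$ has corank $r\leqslant1$ for some prime $p$. Then $E'$ has analytic and algebraic rank $r$, the group $\sha(E'/\Q)$ is finite, and the full Birch--Swinnerton-Dyer formula holds for $E'$.
\end{theorem}

\subsubsection{Quadratic twists}

The next lemma applies the method of Mazur--Rubin \cite{MR1} to two curves at once.

\begin{lemma}\label{lem:twist}
Let $p=2$ and suppose that $E[2]$ is irreducible. There is a product $d$ of primes split in $K$ such that the twist $E^d$ satisfies \eqref{Sel}.
\end{lemma}

\begin{proof}
Let $S_1,S_2\subset\rH^1(\Q,E[2])$ be the $2$-Selmer groups of $E$ and $E^{D_K}$, ordered so that their dimensions satisfy $s_1\geqslant s_2$. By \eqref{Heeg}, the Cassels--Tate pairing and the $2$-parity theorem \cite{Mo}, both $s_1+s_2$ and the corank over $K$ are odd. It suffices to reach $s_1+s_2=1$, so suppose that $s_1\geqslant2$.

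Let $F'$ be generated by $E[2]$, $\sqrt{-1}$, and the square roots of the primes dividing $2ND_K$. The group $\Gal(F'/\Q)$ has a normal subgroup of order $3$ with no invariants in $E[2]$. So restriction to $F'$ is injective on $\rH^1(\Q,E[2])$. Take independent $x,y\in S_1$, and take $w\in S_2$, nonzero if $s_2>0$. The image of $(x,y,w):G_{F'}\to E[2]^3$ is a vector space over $\F_4$, through the subgroup of order $3$, and so it is not a union of four proper subspaces. By the \v Cebotarev theorem there is a prime $\ell$, totally split in $F'$, at which $x$, $y$, $x+y$, and also $w$ if $s_2>0$, have nonzero localization.

This $\ell$ splits in $K$ and is a square at all places dividing $2ND_K\infty$. Twisting by $\ell$ therefore changes the local conditions only at $\ell$. There it replaces the unramified subspace by a complementary Lagrangian \cite[Lem.~2.11]{MR1}. By reciprocity, the localizations at $\ell$ of the old and new Selmer groups are orthogonal. So if $S_i$ has localization of dimension $r_i$, its dimension changes to $s_i'$ with $s_i-r_i\leqslant s_i'\leqslant s_i-2r_i+2$.

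Thus $s_1'=s_1-2$, and the sum decreases unless $s_2=0$ and $s_2'=2$. In that case the sum is unchanged, and both new groups are nonzero since $s_1$ is odd. So the sum decreases at the next step.
\end{proof}

\subsection{Proof of the main conjecture}

\begin{proof}[Proof of Theorem~\ref{thm:E}]
(a) We can choose $\phi_0$ and $k$ so that $\vartheta$ reduces to a constituent of $E[p]\otimes\overline\F_p$. Now apply Lemma~\ref{lem:cong}.

(b) Theorem~\ref{thm:OAI} applies to $E$ and $E^{D_K}$. So $L(E/K,s)$ has a simple zero at $s=1$, and the Birch--Swinnerton-Dyer formula holds over $K$ by \cite{Mi}. By \cite[\S V.2]{GZ}, the point $P_K$ has infinite order and this formula reads
\begin{equation}\label{eq:GZ}
[E(K):\Z P_K]^2=c_E^2\cdot\#\sha(E/K)\cdot\prod_{w\mid N}c_w,
\end{equation}
where the $c_w$ are the Tamagawa numbers. By Theorem~\ref{thm:B} it suffices to compare the two sides of Conjecture~\ref{conj} at the trivial character. Write $\approx$ for equality of $p$-adic valuations and $(-)^\wedge$ for $p$-adic completion. Put
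\[
i=[E(K_v)^\wedge:E(K)^\wedge],\qquad i_0=i\cdot\#E(K)[p^\infty]/\#E(\Q_p)[p^\infty],
\]
so that $i_0$ is the same index taken modulo torsion. Both are unchanged if $v$ is replaced by $\bar v$.

The kernel of the localization of $\Sel_{p^\infty}(E/K)$ at $\bar v$ has order $i_0\,\#\sha(E/K)[p^\infty]$. A class in $\rH^1(K^\Sigma/K,T)$ that satisfies the Kummer condition at $v$ satisfies it at $\bar v$ as well, by reciprocity against $P_K$, and so lies in $E(K)^\wedge$. By duality, relaxing the condition at $v$ multiplies the order of the kernel by $i$. So $\#\fX(T)=i\,i_0\,\#\sha(E/K)[p^\infty]$, and \eqref{eq:PT} gives
\[
\mathcal F_\Sigma(T)\approx i^2\cdot\#\sha(E/K)\cdot\prod_{w\mid N_0}\#E(K_w)[p^\infty].
\]
For $w\mid\ell$, the volume of $E(K_w)$ with respect to $\omega_E$ is $c_w\ell^{-1}\#\tilde E_{\rm ns}(\F_\ell)$. With Lemma~\ref{lem:log}(ii) this yields
\[
\#E(K_w)[p^\infty]\approx c_w\,\mathcal P_w(T)(\mathbf 1)\quad(w\mid N_0),\qquad i\approx\frac{c_v\,c_E\,\sL_E(\mathbf 1)}{[E(K):\Z P_K]}.
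\]
Substituting and using \eqref{eq:GZ}, we find that $\mathcal F_\Sigma(T)\approx\mathcal L_E(\mathbf 1)\prod_{w\mid N_0}\mathcal P_w(T)(\mathbf 1)\neq0$. By \eqref{eq:char}, the quotient of $\mathcal L_E$ by a characteristic power series of $\fX_E$ is a unit.

(c) By (a) we may assume that $E[2]$ is irreducible. The twist $E^d$ of Lemma~\ref{lem:twist} satisfies \eqref{Heeg} and \eqref{Sel}, and hence Conjecture~\ref{conj} by (b). Since $E^d[2]\simeq E[2]$, Lemma~\ref{lem:cong} applies.

Finally, Conjecture~\ref{conj} says that $\ord_\fP\sL_E=\sum_jd_j$. By \eqref{eq:min} we then have $\ord_\fP\Theta_i=\sum_{j>i}d_j$. The formulas for the Fitting ideals follow, since $(\fX_E)_\fP\simeq\bigoplus_j(\Lambda_\fP/\fP^{d_j})^2$.
\end{proof}

\end{document}
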